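\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\DIV}{div}

\title[Quasi-linearity of energy-critical gauge theories]{Quasi-linearity of the energy-critical Yang--Mills and Maxwell--Klein--Gordon systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

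\begin{abstract}
We first show that on $\R^{1+4}$ an electric field of arbitrarily small energy can rotate the colour of an incoming wave by a large angle, which depends on the direction of arrival.

We then deduce that the flow maps of the Yang--Mills and Maxwell--Klein--Gordon systems are not uniformly continuous on any ball of the energy space, at any positive time and in any gauge. In particular, the Lipschitz bounds below scaling of Krieger--Tataru and Oh--Tataru do not extend to the energy norm. For the group $SU(2)$ we also construct perturbations, with energy tending to zero, of linear Maxwell waves of bounded energy, whose evolutions concentrate an instanton and have unbounded scattering norm.

\medskip
\noindent\textbf{Keywords:} flow map, quasi-linearity, Yang--Mills, Maxwell--Klein--Gordon, critical regularity, instanton.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

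An evolution equation can be classified by the way its solutions depend on the data. A contraction argument around the linear equation produces a locally Lipschitz flow map, and one then calls the problem \emph{semi-linear}. When the flow map is continuous but lacks this regularity, the problem is called \emph{quasi-linear}. The distinction cannot be read from the number of derivatives in the nonlinearity, as the KP-I equation \cite{MST} and the Benjamin--Ono equation \cite{KoT} show. Failure of uniform continuity is a strong form of quasi-linearity. It is known, for instance, for wave maps at critical regularity \cite{DG} and for water waves \cite{Said}.

In the Lorenz gauge the Yang--Mills and Maxwell--Klein--Gordon systems take the form
\[
\Box A=A\cdot\p A+A\cdot A\cdot A,
\]
and on $\R^{1+4}$ the energy space $\dot H^1\times L^2$ is invariant under their scaling. Perturbative methods apply above this regularity \cite{KlT,Se}, and also in critical Besov spaces with additional angular regularity \cite{St}. In the energy space, small data global well-posedness was proved by Krieger, Sterbenz and Tataru \cite{KST} for Maxwell--Klein--Gordon and by Krieger and Tataru \cite{KT} for Yang--Mills. The large data theory is due to Oh and Tataru \cite{OT1,OT2,OT3} and, for Maxwell--Klein--Gordon, independently to Krieger and L\"uhrmann \cite{KL}.

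These works treat one interaction non-perturbatively, and they obtain only continuity of the flow in the energy norm. Lipschitz dependence is proved in $\dot H^s\times\dot H^{s-1}$ for $s<1$ close to $1$ \cite{KT,OT2}, or with respect to the scalar field when the Maxwell data are fixed \cite{KST}. To our knowledge it has remained open whether this reflects the equations or the methods. In particular, a better gauge might have restored Lipschitz dependence. The negative result of \cite{Ho} concerns the smoothness of the flow in the Lorenz gauge on $\R^{1+3}$, and does not bear on this question.

We settle it in the following form:
\begin{itemize}
\item neither flow is uniformly continuous on any ball of the energy space, at any positive time;
\item the failure is detected by the energy density, so no gauge removes it;
\item for Yang--Mills it changes the dynamics: a perturbation of vanishing energy can make a linear wave of bounded energy concentrate an instanton.
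\end{itemize}

\subsection{The equations}
We use the metric $\mathrm{diag}(-1,1,1,1,1)$, so that $\Box=-\p_t^2+\Delta$, and we write $\p=(\p_t,\nabla)$ and $r=|x|$. Let $\g$ be the Lie algebra of a compact group, and assume that it is not abelian. It then contains a copy of $\su$, with a basis satisfying $[\tau_1,\tau_2]=\tau_3$ and its cyclic permutations. We fix an invariant inner product on $\g$ for which this basis is orthonormal. The Yang--Mills system for a $\g$-valued one-form $A$ is
\begin{equation}\label{YM}
D^\mu F_{\mu\nu}=0,\qquad D_\mu=\p_\mu+[A_\mu,\cdot],\qquad F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu+[A_\mu,A_\nu].
\end{equation}
It is invariant under gauge transformations and under $A\mapsto\lambda A(\lambda t,\lambda x)$. The energy in a set $B\subset\R^4$ is the gauge-invariant quantity
\[
\E_B(A(t))=\frac12\int_B\sum_{\mu<\nu}|F_{\mu\nu}(t,x)|^2\,dx,\qquad \E=\E_{\R^4}.
\]
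The data are $(a,e)=(A_j,F_{0j})$ at the initial time. We denote by $\mathcal H$ the set of $(a,e)\in\dot H^1\times L^2$ that satisfy the Gauss law $\p_je_j+[a_j,e_j]=0$, with the distance given by the norm $(\norm{\nabla a}_{L^2}^2+\norm{e}_{L^2}^2)^{1/2}$.

We say that $(a,e)$ is a \emph{Maxwell datum} if $a$ and $e$ are smooth, compactly supported, divergence free, and take values in one fixed line of $\g$. All brackets then vanish, and the solution is a free wave.

In a backward light cone, a smooth solution is determined up to gauge by its data on the base. Our statements only involve such cones, so they apply to the flows of \cite{KST,KT,OT1,OT2} wherever these are defined.

\subsection{Quasi-linearity of the Yang--Mills system}

\begin{theorem}\label{T1}
Let $(a,e)\in\mathcal H$, $\delta>0$ and $t_*>0$. There are smooth data $(a_n,e_n)$ and $(a_n,e_n')$ in $\mathcal H$, at distance less than $\delta$ from $(a,e)$, and balls $B_n$ with radii tending to $0$, with the following properties. First,
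\[
\norm{e_n-e_n'}_{L^2}\to0 .
\]
Second, the solutions $A_n$ and $A_n'$ with these data at $t=0$ are smooth on the backward light cone of $\{t_*\}\times B_n$, and
\[
\E_{B_n}(A_n(t_*))\to0,\qquad \liminf_{n\to\infty}\E_{B_n}(A_n'(t_*))\geq\frac{\delta^2}{50}.
\]
\end{theorem}

\begin{remark}
The two data have the same connection $a_n$. A gauge condition imposed on the connection, such as the Coulomb or the caloric one, therefore rotates $e_n$ and $e_n'$ in the same way and does not change their distance. At time $t_*$ the curvatures are at distance at least $\delta/5-o(1)$ in $L^2$, whatever gauges are used. Since the curvature is a Lipschitz function of $(A_j,F_{0j})$ on bounded subsets of $\dot H^1\times L^2$, the flow is not uniformly continuous in any gauge in which the solutions stay bounded. In particular, the weak Lipschitz bounds of \cite{KT,OT2} fail at $s=1$.
\end{remark}

For the next result take $\g=\su$. Identify $\R^4$ with the quaternions and $\su$ with the imaginary quaternions. The instanton of \cite{BPST} is the static solution $Q=\IM(\bar x\,dx)/(1+|x|^2)$.

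\begin{theorem}\label{T2}
There are Maxwell data $(a_n,e_n)$ of energy less than $6\E(Q)$, smooth compactly supported data $(a_n,e_n')\in\mathcal H$ with $\norm{e_n-e_n'}_{L^2}\to0$, and scales $\lambda_n\to0$, with the following property. The solution $A_n'$ with data $(a_n,e'_n)$ at $t=0$ is smooth on the backward light cone of $\{1+n\lambda_n\}\times B(0,n\lambda_n)$, and in a suitable gauge
\begin{equation}\label{bubble}
\sup_{|t|\leq n}\norm{\lambda_nA_n'(1+\lambda_nt,\lambda_n\,\cdot)-Q}_{H^1(B(0,n))}\to0 .
\end{equation}
Moreover, the $L^5_{t,x}$ norm of $A_n'$ on this cone tends to infinity in every gauge.
\end{theorem}

\begin{remark}
By the Strichartz estimates, the Maxwell solutions with data $(a_n,e_n)$ are bounded in $L^5(\R^{1+4})$. For energy-critical semi-linear wave equations, bounds on the energy and on the scattering norm of a solution give a neighbourhood of fixed size on which the scattering norm stays bounded. Theorem \ref{T2} shows that this long-time perturbation principle is false for \eqref{YM}, even around linear solutions. We do not claim that $A_n'$ blows up, nor that the constant $6$ is optimal.
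\end{remark}

\subsection{Quasi-linearity of the Maxwell--Klein--Gordon system}
Here $A$ is a real one-form, $\phi$ is a complex function, $D_\mu=\p_\mu+iA_\mu$, $F=dA$, and
\begin{equation}\label{MKG}
\p^\mu F_{\nu\mu}=\IM(\phi\overline{D_\nu\phi}),\qquad D^\mu D_\mu\phi=0 .
\end{equation}
The data are $(a,e,\phi_0,\phi_1)=(A_j,F_{0j},\phi,D_t\phi)\in(\dot H^1\times L^2)^2$, subject to $\DIV e=\IM(\phi_0\overline{\phi_1})$. The energy density contains the additional term $\frac12\sum_\mu|D_\mu\phi|^2$.

\begin{theorem}\label{T3}
Theorem \ref{T1} holds for the system \eqref{MKG}, with two sequences of data that differ only in the electric field $e$.
\end{theorem}

\subsection{Strategy of the proof}
Consider a superposition of plane waves
\[
\int_{\Sp}h(t+x\cdot\theta,\theta)\,d\theta,
\]
which focuses near the origin at unit scale. We take as datum its value at a very early time $-T$, when it lies outside the ball $B(0,T)$, and we place an electric field of colour $\tau_3$ inside that ball. The plane wave arriving from the direction $\theta$ is parallel transported by the resulting potential, so its colour turns through an angle $\chi(\theta)$. This angle is not controlled by the energy: we obtain $\chi(\theta)=m\theta_1$ with a field of $L^2$ norm at most $1/m$.

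We now take an incoming wave of a single colour, with an amplitude that oscillates in $\theta$ at frequency $m$. Without the perturbation it is an exact linear solution, and its plane waves cancel near the origin. With the perturbation, the rotation undoes the oscillation. Amplitudes can be chosen so that the rotated wave converges weakly to any prescribed non-abelian incoming wave (Theorem \ref{Tmain}).

The main difficulty is to pass to this weak limit in the nonlinear equation, since there is no uniform angular regularity. We work in a backward cone, where the wave occupies a shell of bounded thickness. There, translations and the scaling vector field alone give enough decay.

Several ingredients come from earlier work. The action of a small low frequency wave on a high frequency one is the mechanism of \cite{KoT}. Data obtained by running a focused linear wave backward in time are used in \cite{Said}. Plane waves with a direction-dependent gauge factor are the basis of the parametrices in \cite{RT,KST,KT}, and related colour rotations are known in physics as colour memory \cite{PRS}. The thin shell is the geometry of Christodoulou's short pulses \cite{Ch}. Recovering second derivatives from the equation and the scaling field is an idea of Klainerman and Sideris \cite{KlS}.

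\section{Study of a model system}

Let $V$ be a finite-dimensional Euclidean space and $J$ a skew-symmetric operator on $V$. Given a smooth real one-form $\beta$ with $\beta_0=0$, we consider the following system for a $V$-valued function $H$:
\begin{equation}\label{model}
\begin{gathered}
\Box H+2\beta^\mu J\p_\mu H=(\p\beta+\beta\cdot\beta)\cdot H+\N_\beta(H),\\
\N_\beta(H)=H\cdot\p H+\beta\cdot H\cdot H+H\cdot H\cdot H .
\end{gathered}
\end{equation}
Each product stands for a fixed multilinear expression with constant coefficients.

\subsection{Prerequisites on the Cauchy problem}
Fix $L>0$ and $t_1<L$, and put
\[
K=\{t\leq t_1,\ t+|x|\leq L\},\qquad \Sigma_t=\{x:|x|\leq L-t\}.
\]
In this section and in the appendix, norms of functions of $(t,x)$ at a fixed time $t$ are taken on $\Sigma_t$. We use two standard facts about semi-linear wave systems, which follow from energy estimates in cones (see e.g.\ \cite{So}).
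\begin{itemize}
\item Smooth data on a slice of $K$ generate a unique smooth solution, which continues in $K$ as long as $H$ and $\p H$ stay bounded. It vanishes in any backward cone on whose base the data vanish.
\item Suppose a solution is smooth on the compact part of $K$ above a slice. If smooth data converge to its data in $H^k\times H^{k-1}$, $k\geq4$, and the coefficients converge in $C^\infty$, then the corresponding solutions are eventually smooth on the same set, and converge in $H^k\times H^{k-1}$ uniformly on slices.
\end{itemize}

A \emph{profile} is a function $h\in C_c^\infty(\R_v\times\Sp_\theta;V)$, supported in $v\geq0$, with $\int h\,dv=0$. It defines the free wave
\[
W[h](t,x)=\int_{\Sp}h(t+x\cdot\theta,\theta)\,d\theta,
\]
which vanishes for $t+|x|\leq0$. Let $\hat h$ be the Fourier transform in $v$. Plancherel's theorem in the variable $\xi=\sigma\theta$ gives, with an absolute constant $c_0$,
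\begin{equation}\label{planch}
\norm{h}^2:=\frac12\int_{\R^4}|\p W[h]|^2dx=c_0\int_{\Sp}\int_\R|\hat h(\sigma,\theta)|^2\frac{d\sigma}{|\sigma|}\,d\theta .
\end{equation}

Let $t\leq-L$ and $x\in\Sigma_t$. The integrand in $W[h]$ vanishes unless $x\cdot\theta\geq|t|\geq|x|-L$. Hence
\begin{equation}\label{cap}
\text{only a cap of measure $O(|t|^{-3/2})$ contributes, and on it }0\leq t+x\cdot\theta\leq L .
\end{equation}
In particular $\norm{W[h](t)}_{L^\infty}=O(|t|^{-3/2})$.

\begin{definition}\label{inc}
A smooth solution $H$ on $K$ of \eqref{model} with $\beta=0$ has \emph{incoming profile} $h$ if
\begin{enumerate}
\item[(i)] $H=0$ for $t+|x|\leq0$;
\item[(ii)] $\norm{H(t)}_{L^\infty}=O(|t|^{-p})$ as $t\to-\infty$, for some $p>1$;
\item[(iii)] $\norm{\p(H-W[h])(t)}_{L^2}\to0$ as $t\to-\infty$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{Tmodel}
Let $H$ have incoming profile $h$, and let $h_m$, $m\geq1$, be profiles such that
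\begin{enumerate}
\item[(H1)] $\sup_m\norm{\p_v^kh_m}_{L^\infty}<\infty$ for every $k$;
\item[(H2)] $\N_0(W[h_m])=0$;
\item[(H3)] $\exp(m\theta_1J)h_m\to h$ in the sense of distributions.
\end{enumerate}
Then there are $T_m\to\infty$ and divergence-free fields $E_m\in C_c^\infty(B(0,T_m);\R^4)$, with $\norm{E_m}_{L^2}\leq1/m$, for which the following holds.

Let $\beta_m$ be the free wave with data $(0,E_m)$ at $t=-T_m$. Let $H_m$ solve \eqref{model} with $\beta=\beta_m$ and with the same data as $W[h_m]$ at $t=-T_m$. For large $m$, $H_m$ is smooth on $K\cap\{t\geq-T_m\}$. Near $t=-T_m$ it equals $W[h_m]$, and its support is disjoint from that of $\beta_m$. Finally, $\beta_m\to0$ and $H_m\to H$ in $C^\infty$ on compact subsets of $K$.
\end{theorem}

\subsection{Definition of the ansatz}
Fix $m$. Let $E\in C_c^\infty(B(0,1);\R^4)$ be divergence free, and let $b$ solve
\[
\Box b=0,\qquad b(-1)=0,\qquad \p_tb(-1)=E .
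\]
Define the angle of rotation
\begin{equation}\label{chi}
\chi(t,x,\theta)=\int_{-1}^t\theta\cdot b\big(s,x+(t-s)\theta\big)\,ds,\qquad\text{so that}\qquad(\p_t-\theta\cdot\nabla)\chi=\theta\cdot b .
\end{equation}
For a large number $T$ put
\[
E_m(x)=T^{-2}E(x/T),\qquad\beta_m(t,x)=T^{-1}b(t/T,x/T),\qquad g=\exp\big(\chi(t/T,x/T,\theta)J\big).
\]
Then $\norm{E_m}_{L^2}=\norm{E}_{L^2}$. Our approximate solution is
\[
U_m(t,x)=\int_{\Sp}g(t,x,\theta)\,h_m(t+x\cdot\theta,\theta)\,d\theta .
\]
We write $S=t\p_t+x\cdot\nabla$, and $Z^I$ for a product of $|I|$ vector fields among $\p_t,\p_1,\dots,\p_4,S$.

\subsection{Key lemma and proof of the theorem}

\begin{lemma}\label{key}
\begin{enumerate}
\item One can choose $E$ with $\norm{E}_{L^2}\leq1/m$ and $\chi(0,0,\theta)=m\theta_1$.
\item With this $E$, one can choose $T=T_m\to\infty$ so that the following holds. We have $\beta_m\to0$ and $U_m\to W[h]$ in $C^\infty_{loc}$. Near $t=-T_m$ we have $H_m=W[h_m]$, with support disjoint from that of $\beta_m$. For every $N\geq10$ there are $R$ and $C$ such that, for large $m$, $H_m$ is smooth on $K\cap\{-T_m\leq t\leq-R\}$ and satisfies there
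\[
\sum_{|I|\leq N-3}\norm{Z^IH_m(t)}_{L^\infty}\leq C|t|^{-11/10},\qquad\norm{\p(H_m-U_m)(t)}_{L^2}\leq C|t|^{-2/5}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Tmodel}]
Fix $N\geq10$. By Lemma \ref{key}, every subsequence of $(H_m)$ has a further subsequence that converges in $C^{N-4}$ on compact subsets of $K\cap\{t\leq-R\}$. The limit $\tilde H$ solves \eqref{model} with $\beta=0$, vanishes for $t+|x|\leq0$, and satisfies
\[
|\tilde H|+|\p\tilde H|\leq C|t|^{-11/10},\qquad\norm{\p(\tilde H-W[h])(t)}_{L^2}\leq C|t|^{-2/5}.
\]
The difference $z=H-\tilde H$ obeys
\[
|\Box z|\leq C\big(|H||\p z|+|\p\tilde H||z|+(|H|^2+|\tilde H|^2)|z|\big).
\]
By (ii) and the Poincar\'e inequality \eqref{poinc}, $\norm{\Box z}_{L^2}\leq C|t|^{-p'}\norm{\p z}_{L^2}$ for some $p'>1$. By (iii), $\norm{\p z}_{L^2}\to0$ as $t\to-\infty$. The energy inequality \eqref{energy} and Gronwall's lemma give $z=0$.

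Thus the whole sequence converges to $H$ in $C^{N-4}$, locally on $K\cap\{t\leq-R\}$. The stability property recalled above, applied from the slice $t=-R$, extends existence and convergence up to $t=t_1$. Since $N$ is arbitrary, and time derivatives are recovered from the equation, the convergence holds in $C^\infty$.
\end{proof}

\subsection{Proof of point 1 of Lemma \ref{key}}
Let $\Phi(q)=q_+^{-1/2}$. Poisson's formula in four space dimensions reads
\[
b(-1+\tau,x)=\frac1{2\pi^2}\int\Phi'\big(\tau^2-|x-y|^2\big)E(y)\,dy,\qquad\tau>0,
\]
where $\Phi'$ is the distributional derivative. At $\tau=1-s$ and $x=s\theta$, with $0\leq s<1$, the argument of $\Phi'$ is
\[
q=1-|y|^2-2s(1-\theta\cdot y),
\]
which is affine in $s$. Therefore
\[
b(-s,s\theta)=-\frac1{4\pi^2}\frac d{ds}\int\Phi(q)\frac{E(y)}{1-\theta\cdot y}\,dy .
\]
The last integral vanishes for $s$ near $1$, because the ball $B(s\theta,1-s)$ then misses the support of $E$. Integrate in $s$, and then integrate by parts in $y$ using $\DIV E=0$:
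\begin{equation}\label{hol}
\begin{split}
\chi(0,0,\theta)&=\frac1{4\pi^2}\int\frac{\theta\cdot E(y)}{(1-\theta\cdot y)\sqrt{1-|y|^2}}\,dy\\
&=\frac1{4\pi^2}\int\log(1-\theta\cdot y)\frac{y\cdot E(y)}{(1-|y|^2)^{3/2}}\,dy .
\end{split}
\end{equation}

For $\psi\in C_c^\infty((0,1))$ take
\[
E_j=\p_k\big(\psi(r)(x_k\delta_{j1}-x_j\delta_{k1})\big).
\]
This field is divergence free, $x\cdot E=3x_1\psi(r)$, and $\norm{E}_{L^2}\leq C\norm{\psi'}_{L^2(0,1)}$. By rotational symmetry and the power series of the logarithm,
\[
\int_{\Sp}\log(1-r\theta\cdot\omega)\,\omega\,d\omega=-c(r)\theta,\qquad c(r)\geq r\int_{\Sp}\omega_1^2\,d\omega .
\]
So \eqref{hol} becomes
\[
\chi(0,0,\theta)=-\theta_1\,\mathcal I(\psi),\qquad\mathcal I(\psi)=\frac3{4\pi^2}\int_0^1\frac{c(r)r^4\psi(r)}{(1-r^2)^{3/2}}\,dr .
\]

Fix a nonzero $\varphi\geq0$ in $C_c^\infty((1,2))$, and for $M\geq1$ put
\[
\psi_M(r)=(1-r)^{1/2}\,\varphi\Big(\frac1M\log\frac1{1-r}\Big).
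\]
Then $\norm{\psi_M'}_{L^2}\leq CM^{1/2}$ and $\mathcal I(\psi_M)\geq M/C$. The choice $\psi=-m\psi_M/\mathcal I(\psi_M)$ gives $\chi(0,0,\theta)=m\theta_1$ and $\norm{E}_{L^2}\leq CmM^{-1/2}$. It remains to take $M$ large. \qed

\subsection{Proof of point 2 of Lemma \ref{key}}
We drop the index $m$ from $\beta_m$, $U_m$ and $T_m$. The constants $C$ depend on $N$, $L$, the system and the bounds in (H1), but not on $m$, $T$ or $R$.

\subsubsection*{Choice of $T$}
The field $S$ commutes with rescaling and vanishes at the origin, while each derivative $\p$ produces a factor $T^{-1}$. Hence there is $\Lambda\geq1$, depending on $m$ but not on $T\geq1$, such that with $\eta=\Lambda/T$,
\begin{equation}\label{coef}
\begin{gathered}
|Z^I\beta|+|Z^I\p g|\leq\eta,\qquad|Z^I\p\beta|+|Z^I\p^2g|\leq\eta^2,\\
\big|Z^I\big(g-\exp(m\theta_1J)\big)\big|\leq\eta\,(1+|t|+|x|)
\end{gathered}
\end{equation}
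for $|t|\leq T$, $|x|\leq2T$, $\theta\in\Sp$ and $|I|\leq m$. Choose $T\geq3$ with $\log T\geq m\Lambda$. Since $(\log s)/s$ decreases for $s\geq3$,
\begin{equation}\label{eta}
\eta\,|t|\leq\frac1m\log|t|\qquad\text{for }3\leq|t|\leq T .
\end{equation}
In particular $T\to\infty$ and $\eta\to0$ as $m\to\infty$. By \eqref{coef} and (H1), both $\beta$ and $U-W[\exp(m\theta_1J)h_m]$ tend to $0$ in $C^\infty_{loc}$. The waves $W[\exp(m\theta_1J)h_m]$ are bounded in every $C^k$ by (H1), and converge to $W[h]$ as distributions by (H3). So $U\to W[h]$ in $C^\infty_{loc}$.

\subsubsection*{The initial layer}
Let $E$ be supported in $|x|\leq r_0<1$. For $t\geq-T$, $\beta$ is supported in $|x|\leq(1+r_0)T+t$, whereas $W[h_m]$ is supported in $|x|\geq-t$. These sets are disjoint for $-T\leq t<-(1+r_0)T/2$, and (H2) shows that $H_m=W[h_m]$ for such times. For the same times and $|x|\geq|t|$, the ray in the definition of $g$ avoids the support of $\beta$. So $g$ is the identity there, and $U=W[h_m]$ as well. Thus
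\[
\alpha:=H_m-U
\]
vanishes identically near $t=-T$. By finite speed of propagation it also vanishes for $t+|x|\leq0$.

\subsubsection*{The error of the ansatz}
From now on $m\geq N+1$ and $-T\leq t\leq-R$, where $R\geq\max(3,L,|t_1|)$. All functions below are supported in the shell $|t|\leq|x|\leq|t|+L$, whose volume is at most $C|t|^3$.

By \eqref{coef} and \eqref{eta}, $|Z^Ig|\leq C\log|t|$ on the shell. Since $S(t+x\cdot\theta)=t+x\cdot\theta$, it follows from (H1) and \eqref{cap} that
\begin{equation}\label{Ubound}
|Z^IU|\leq C|t|^{-3/2}\log|t|,\qquad|I|\leq N+1 .
\end{equation}
The phase $t+x\cdot\theta$ has null gradient, and by \eqref{chi} the terms containing $\p_vh_m$ cancel. This leaves
\[
\Box U+2\beta^\mu J\p_\mu U=\int_{\Sp}\big(\Box g+2\beta^\mu J\p_\mu g\big)h_m(t+x\cdot\theta,\theta)\,d\theta .
\]
This expression and the term $(\p\beta+\beta\cdot\beta)\cdot U$ are $O(\eta^2|t|^{-3/2}\log|t|)$, while $\N_\beta(U)=O(|t|^{-3}\log^2|t|)$. The same bounds hold after applying $Z^I$, $|I|\leq N$. So $U$ solves \eqref{model} up to an error $\mathcal F$ with
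\begin{equation}\label{res}
\sum_{|I|\leq N}\norm{Z^I\mathcal F(t)}_{L^2}\leq C|t|^{-3/2}\log^2|t| .
\end{equation}

\subsubsection*{The bootstrap}
Put
\[
X(t)=\sum_{|I|\leq N}\norm{\p Z^I\alpha(t)}_{L^2},\qquad Y(t)=\sum_{|I|\leq N-3}\norm{Z^I\alpha(t)}_{L^\infty}.
\]
Suppose that $H_m$ is smooth and $Y(t)\leq|t|^{-11/10}$ on an interval $[-T,t')$, with $t'\leq-R$.

Subtract the equations for $H_m$ and $U$, and apply $Z^I$, using $\Box S=(S+2)\Box$ and $[\p,S]=\p$. Each term other than those coming from $\mathcal F$ contains a factor $Z^{I'}\alpha$, and at most one such factor has $|I'|>N-3$. We put the factor of highest order in $L^2$, using \eqref{poinc} if it is not of the form $\p Z^{I''}\alpha$. The other factors are bounded in $L^\infty$ by \eqref{coef}, \eqref{Ubound} and $Y$. With \eqref{res} this gives
\begin{equation}\label{box}
\sum_{|I|\leq N}\norm{\Box Z^I\alpha(t)}_{L^2}\leq C\big(\eta+|t|^{-11/10}\big)X(t)+C|t|^{-3/2}\log^2|t| .
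\end{equation}
Since $X(-T)=0$, the energy inequality \eqref{energy} and Gronwall's lemma yield
\[
X(t)\leq C\int_{-T}^t\exp\big(C\eta(t-s)\big)\,|s|^{-3/2}\log^2|s|\,ds .
\]
By \eqref{eta}, the exponential is at most $|s|^{C/m}$, hence at most $|s|^{1/20}$ for large $m$. Therefore
\[
X(t)\leq C|t|^{-2/5}.
\]
By \eqref{eta} again, the left side of \eqref{box} is then at most $C|t|^{-7/5}\log|t|$. Apply the inequality \eqref{sob} to $Z^I\alpha$ for $|I|\leq N-3$:
\[
Y(t)\leq C|t|^{-3/4}\big(|t|^{-2/5}+|t|^{-2/5}\log|t|\big)\leq C|t|^{-23/20}\log|t| .
\]
If $R$ is large, independently of $m$, this is at most $\frac12|t|^{-11/10}$. The bootstrap closes, and the continuation criterion shows that $H_m$ is smooth up to $t=-R$. The bounds on $X$ and $Y$, together with \eqref{Ubound}, prove the lemma. \qed

\section{Quasi-linearity of the Yang--Mills system}

\subsection{Reduction to the model system}
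Let $\beta$ be a divergence-free free wave with $\beta_0=0$. Then $\beta\tau_3$ solves \eqref{YM}. Denote its covariant derivative and curvature by $\bar D$ and $\bar F$. For $A=\beta\tau_3+H$ and $\Gamma=\bar D^\mu H_\mu$, a direct computation gives
\[
D^\mu F_{\mu\nu}=\mathcal R_\nu-D_\nu\Gamma,
\]
where
\[
\mathcal R_\nu=\bar D^\mu\bar D_\mu H_\nu+2[H^\mu,\bar F_{\mu\nu}]+[H^\mu,2\bar D_\mu H_\nu-\bar D_\nu H_\mu]+[H^\mu,[H_\mu,H_\nu]] .
\]
The system $\mathcal R=0$ has the form \eqref{model}, with $V=\R^5\otimes\su$ and $J=\ad\tau_3$. For $\beta=0$ it is the Yang--Mills system in the Lorenz gauge.

If $\mathcal R=0$, the identity $D^\nu D^\mu F_{\mu\nu}=0$ gives $D^\nu D_\nu\Gamma=0$. So if $\Gamma$ vanishes near the base of a cone, it vanishes in the cone, and $A$ solves \eqref{YM} there.

We call a profile \emph{transversal} if $h_0=0$ and $\theta_jh_j=0$. The wave $W[h]$ is then divergence free.

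\subsection{Approximation from almost abelian data}

\begin{theorem}\label{Tmain}
Let $A$ be a smooth $\su$-valued solution of \eqref{YM} on $K$, in the Lorenz gauge, with a transversal incoming profile $h$. There are $T_m\to\infty$, Maxwell data $(a_m,e_m)$ with energy tending to $3\norm{h}^2$, and smooth compactly supported data $(a_m,e_m')\in\mathcal H$ with $\norm{e_m-e_m'}_{L^2}\to0$, such that:
\begin{enumerate}
\item the solutions with data $(a_m,e_m')$ at $t=-T_m$ are smooth on $K\cap\{t\geq-T_m\}$ and, in a suitable gauge, converge to $A$ in $C^\infty$ on compact subsets of $K$;
\item if $\langle h,\tau_3\rangle=0$, the solutions with data $(a_m,e_m)$ at $t=-T_m$ converge to $0$ in the same sense.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the unit vectors
\[
\gamma(s)=\tfrac1{\sqrt3}\big(\sqrt2\cos s\,\tau_1+\sqrt2\sin s\,\tau_2+\tau_3\big)=\exp(sJ)\gamma(0).
\]
The average of $3\gamma(s)\otimes\gamma(s)$ over a period is the identity of $\su$. Put
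\[
h_m(v,\theta)=3\,\langle h(v,\theta),\gamma(m\theta_1)\rangle\,\gamma(0).
\]
These are transversal profiles that satisfy (H1). They take values in the line spanned by $\gamma(0)$, which gives (H2). By the Riemann--Lebesgue lemma,
\[
\exp(m\theta_1J)h_m=3\langle h,\gamma(m\theta_1)\rangle\gamma(m\theta_1)\rightharpoonup h,\qquad h_m\rightharpoonup\sqrt3\,\langle h,\tau_3\rangle\gamma(0).
\]
The first limit is (H3). The same lemma and \eqref{planch} give $\norm{h_m}^2\to3\norm{h}^2$.

Apply Theorem \ref{Tmodel} with $H=A$. Near $t=-T_m$ we have $\Gamma=0$, because $H_m=W[h_m]$ is divergence free and its support is disjoint from that of $\beta_m$. So $\beta_m\tau_3+H_m$ solves \eqref{YM}, and it converges to $A$. Its data at $t=-T_m$ are $(W[h_m],\p_tW[h_m]+E_m\tau_3)$.

It remains to truncate these data outside $\Sigma_{-T_m}$. Let $\tilde h$ be the compactly supported primitive of $h_m$ in $v$, and put $P_{kj}=W[\theta_k\tilde h_j-\theta_j\tilde h_k]$. Then $P$ is antisymmetric, $\p_kP_{kj}=W[h_m]_j$, and $P=0$ for $t+|x|\leq0$. Its spatial Fourier transform is $O(|\xi|^{-3})$ and decays rapidly. Hence $P(t)$ tends to $0$ at infinity, $\p P(t)\in L^4(\R^4)$ and $\p^2P(t)\in L^2(\R^4)$.

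Let $\zeta(x)=\zeta_0(x/\rho)$, where $\zeta_0\in C_c^\infty$ equals $1$ on $B(0,1)$ and $\rho>T_m+L$. At $t=-T_m$ set
\[
(a_m)_j=\p_k(\zeta P_{kj}),\qquad(e_m)_j=\p_k(\zeta\,\p_tP_{kj}),\qquad e_m'=e_m+E_m\tau_3 .
\]
Then $(a_m,e_m)$ is a Maxwell datum, equal to the data of $W[h_m]$ on $\Sigma_{-T_m}$. The norms $\norm{\nabla\zeta}_{L^4}$ and $\norm{\nabla^2\zeta}_{L^2}$ do not depend on $\rho$, so this datum converges to that of $W[h_m]$ in $\dot H^1\times L^2$ as $\rho\to\infty$. Choose $\rho$ so that its energy is within $1/m$ of $\norm{h_m}^2$. The pair $(a_m,e_m')$ satisfies the Gauss law, since $a_m$ vanishes on the support of $E_m$. This proves (1).

For (2), the Maxwell solution equals $W[h_m]$ in $K$. It is bounded in every $C^k$ and tends to $0$ as a distribution.
\end{proof}

\subsection{Making room near an arbitrary datum}

\begin{lemma}\label{room}
For every $\rho>0$, the smooth data that vanish on some ball of radius $\rho$ are dense in $\mathcal H$.
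\end{lemma}

\begin{proof}
Let $(a,e)\in\mathcal H$, and let $(a^0,e^0)\in C_c^\infty$ be $\epsilon$-close to it in $\dot H^1\times L^2$. Put $D^0=\nabla+[a^0,\cdot]$. The inequality $|\nabla|\varphi||\leq|D^0\varphi|$ and the Sobolev inequality give $\norm{\varphi}_{L^4}\leq C\norm{D^0\varphi}_{L^2}$. So $D^0\dot H^1$ is closed in $L^2$.

Let $D^0\varphi$ be the orthogonal projection of $e^0$ onto this subspace, and put $e^1=e^0-D^0\varphi$. Then $(a^0,e^1)\in\mathcal H$, and $e^1$ is smooth by elliptic regularity. By the Gauss law for $(a,e)$,
\[
\norm{D^0\varphi}_{L^2}^2=\int\langle e^0-e,D^0\varphi\rangle+\int\langle e,[a^0-a,\varphi]\rangle\leq C\epsilon\,(1+\norm{e}_{L^2})\norm{D^0\varphi}_{L^2}.
\]
Thus $(a^0,e^1)$ is $O(\epsilon)$-close to $(a,e)$.

Outside a compact set, $a^0=0$ and $e^1$ is harmonic and divergence free. Being in $L^2$, it tends to $0$ at infinity. On a distant ball $B(x_0,2\rho)$ we have $e^1_j=\p_kP_{kj}$, where
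\[
P_{kj}(x_0+y)=\int_0^1s^2\big(y_ke_j^1-y_je_k^1\big)(x_0+sy)\,ds .
\]
Replace $e^1_j$ by $e_j^1-\p_k(\zeta P_{kj})$, where $\zeta$ is a translate of a fixed cutoff, supported in this ball and equal to $1$ on $B(x_0,\rho)$. The Gauss law is preserved, the new datum vanishes on $B(x_0,\rho)$, and the change tends to $0$ in $L^2$ as $|x_0|\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Take a transversal profile $h$ with values in the line of $\tau_1$ and with $\norm{h}^2=\delta^2/25$. For instance, $h_j=\kappa(v)(\delta_{j1}-\theta_1\theta_j)\tau_1$ for a suitable $\kappa$. Then $A=W[h]$ is a global solution of \eqref{YM} with incoming profile $h$. Take $t_1=0$, and $L$ so large that $\E_{B(0,L)}(A(0))\geq\delta^2/50$.

Apply Theorem \ref{Tmain}. The squared norms in $\dot H^1\times L^2$ of both sequences of data tend to $6\delta^2/25<\delta^2/4$. At $t=0$, the energy in $B(0,L)$ tends to $0$ for the Maxwell solutions, and to $\E_{B(0,L)}(A(0))$ for the perturbed ones.

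Rescale space and time by the factor $t_*/T_m$, and translate time so that the data are posed at $t=0$. Norms and energies are unchanged. The slice $\{0\}\times B(0,L)$ becomes $\{t_*\}\times B(0,Lt_*/T_m)$.

Let $B(0,\rho_m)$ contain the supports of the rescaled data and the base of the rescaled cone. By Lemma \ref{room} there is a smooth datum, within $\delta/2$ of $(a,e)$, that vanishes on a ball of radius $\rho_m$. Translate our two data into that ball and add this datum to each of them. The sums lie in $\mathcal H$, they are within $\delta$ of $(a,e)$ for large $m$, and the solutions in the cone are unchanged. \qed

\section{Instantons from almost abelian data}

\subsection{Prerequisites on the equivariant problem}
The connection $A=w(t,r)\IM(\bar x\,dx)$, with $A_0=0$, is divergence free. It solves \eqref{YM} exactly when $w$, viewed as a radial function on $\R^6$, solves
\begin{equation}\label{six}
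w_{tt}-\Delta_{\R^6}w=G(w):=12w^2-8r^2w^3 .
\end{equation}
In terms of $f=r^2w$, its energy is a constant multiple of
\begin{equation}\label{ef}
\int_0^\infty\Big(f_t^2+f_r^2+\frac{4f^2(1-f)^2}{r^2}\Big)r\,dr .
\end{equation}
The instanton corresponds to $f=r^2/(1+r^2)$. We use the equivariant threshold theorem of C\^ote, Kenig, Lawrie and Schlag.

\begin{theorem}[{\cite[Theorem 1.1 and Appendix A]{CKLS}}]\label{thr}
Smooth, compactly supported radial data for \eqref{six} with energy less than $2\E(Q)$ generate a global smooth solution. As $t\to\pm\infty$, it approaches a free wave in $\dot H^1\times L^2(\R^6)$.
\end{theorem}

\subsection{A solution with an incoming profile close to the instanton}

\begin{lemma}\label{target}
For every $n\geq1$ there are a global smooth solution $A$ of \eqref{YM} in the Lorenz gauge, a transversal profile $h$ with $\norm{h}^2<2\E(Q)$, and a time $\ell\geq0$, such that $A$ has incoming profile $h$ on every cone $K$ and
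\[
\sup_{|t|\leq n}\norm{A(\ell+t)-Q}_{H^1(B(0,n))}<1/n .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a subthreshold solution.} Let $\rho=3n$, and consider the static datum
\[
f=\min\Big(\frac{r^2}{1+r^2},\ \frac{\rho^4}{\rho^4+r^2}\Big).
\]
The inversion $r\mapsto\rho^2/r$ exchanges the two branches and preserves \eqref{ef}. So the energy equals $2\E_{B(0,\rho)}(Q)<2\E(Q)$. Smooth the corner and cut off far away, keeping this strict inequality and leaving $f$ unchanged for $r\leq2n$. Let $w^*$ be the solution given by Theorem \ref{thr}, and $w^*_{lin}$ its asymptotic free wave at $t=-\infty$. The connection of $w^*$ equals $Q$ for $|t|+|x|\leq2n$.

\emph{Step 2: the wave operator near $w^*_{lin}$.} Let $\mathcal X$ be the space of radial functions with $(w,w_t)\in C_b(\R;\dot H^1\times L^2)$ and $w\in L^2_tL^4_x$ on $\R\times\R^6$. By the Strichartz estimates \cite{KeT}, finite energy free waves lie in $\mathcal X$, and the retarded propagator maps $L^1_tL^2_x$ into $\mathcal X$.

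For radial functions, $\norm{r^2w}_{L^\infty}\leq C\norm{\nabla w}_{L^2}$. So $G$ is a bounded polynomial map from $\mathcal X$ to $L^1L^2$, and on every time interval $I$,
\begin{equation}\label{Gp}
\norm{G'(w)z}_{L^1(I;L^2)}\leq C\big(1+\norm{\nabla w}_{L^\infty L^2}\big)\norm{w}_{L^2(I;L^4)}\norm{z}_{L^2(I;L^4)} .
\end{equation}
The same bound holds for $G(w)$, with $z=w$. Scattering and a continuity argument near $t=\pm\infty$ then show that $w^*\in\mathcal X$.

Consider the equation
\begin{equation}\label{duh}
w(t)=w_{lin}(t)+\int_{-\infty}^t\frac{\sin\big((t-s)\sqrt{-\Delta}\big)}{\sqrt{-\Delta}}\,G(w(s))\,ds .
\end{equation}
Split $\R$ into finitely many intervals on which the factor of $\norm{z}$ in \eqref{Gp} is small. This shows that solutions in $\mathcal X$ are unique, and that the linearization at $w^*$ is invertible. By the implicit function theorem, \eqref{duh} has a solution $w\in\mathcal X$ that depends smoothly on $w_{lin}$, for $w_{lin}$ near $w^*_{lin}$ in the energy norm.

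\emph{Step 3: choice of the profile.} For $\kappa\in C_c^\infty(\R)$ with zero mean put $h=\kappa(v)\IM(\bar\theta\,dx)$. Then $\theta_jh_j=0$ and $W[h]=w_\kappa\IM(\bar x\,dx)$, where
\[
w_\kappa(t,r)=2\pi i\int_\R\hat\kappa(\sigma)\exp(i\sigma t)\,\sigma\,\frac{J_2(\sigma r)}{(\sigma r)^2}\,d\sigma
\]
and $J_2$ is the Bessel function. By radial Fourier inversion on $\R^6$, the map $\kappa\mapsto w_\kappa$ extends to a multiple of an isometry from $\dot H^{-1/2}(\R)$ onto the radial free waves of finite energy. Test functions with zero mean are dense in $\dot H^{-1/2}(\R)$.

We may therefore take $w_{lin}=w_\kappa$ so close to $w^*_{lin}$ that the connection $A$ of $w$ has energy less than $2\E(Q)$, and is as close to $Q$ on $[-n,n]\times B(0,n)$ as we wish. As $t\to-\infty$, $w(t)\to0$ in $L^3(\R^6)$ while $f$ stays bounded. So the cubic and quartic terms in \eqref{ef} tend to $0$, and $\E(A)=\norm{h}^2$. Finally, translate time by some $\ell\geq0$ so that $\kappa$ is supported in $v\geq0$.

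\emph{Step 4: regularity.} The curve $s\mapsto w_\kappa(\cdot+s)$ is smooth in the energy norm, and by uniqueness it corresponds to the solutions $w(\cdot+s)$. Hence $\p_t^kw\in\mathcal X$ for all $k$, and so $\p_t^kw\in L^\infty_tL^4_x$. The equations
\[
\Delta\p_t^kw=\p_t^{k+2}w-\p_t^kG(w)
\]
give $\p_t^kw\in L^\infty_t\dot H^2_x\subset L^\infty_tL^6_x$, then $\p_t^kw\in L^\infty_tW^{2,3}_{loc}$. The usual elliptic bootstrap now shows that $w$ is smooth.

\emph{Step 5: the conditions of Definition \ref{inc}.} Let $\mathcal C=\{t+r\leq0\}$, where $w_\kappa=0$. The propagator in \eqref{duh} is causal, so for $I=(-\infty,t)$,
\[
\norm{1_{\mathcal C}w}_{L^2(I;L^4)}\leq C_w\norm{w}_{L^2(I;L^4)}\norm{1_{\mathcal C}w}_{L^2(I;L^4)} .
\]
Thus $w=0$ in $\mathcal C$ for very negative times, and then in all of $\mathcal C$. This is (i).

Integrating from $r=|t|$ gives $|w|\leq C|t|^{-5/2}\norm{\nabla w}_{L^2(\R^6)}$ on $\Sigma_t$. This is (ii), with $p=3/2$. By Hardy's inequality,
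\[
\norm{\p(A-W[h])}_{L^2(\R^4)}\leq C\norm{\p(w-w_\kappa)}_{L^2(\R^6)},
\]
and the right side tends to $0$ as $t\to-\infty$. This is (iii).
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
For each $n$, apply Theorem \ref{Tmain} to the solution of Lemma \ref{target}, with $t_1=\ell+n$ and $L=\ell+2n$. Take $m$ so large that $T_m\geq n$, $\norm{e_m-e_m'}_{L^2}\leq1/n$, the Maxwell datum has energy less than $6\E(Q)$, and the perturbed solution satisfies the final inequality of the lemma. Rescale by $\lambda_n=1/(T_m+\ell)$ and translate time, so that $t=-T_m$ becomes $t=0$ and $t=\ell$ becomes $t=1$. This proves \eqref{bubble}.

Let $A^{(n)}$ be the rescaled connections that appear in \eqref{bubble}. The $L^5_{t,x}$ norm is scale invariant. Suppose that, along a subsequence, gauge transforms $\tilde A^{(n)}$ of $A^{(n)}$ are bounded in $L^5([-n,n]\times B(0,1))$. Then there are times $|t_n|\leq n$ with $\tilde A^{(n)}(t_n)\to0$ in $L^5(B(0,1))$.

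At these times, the $SU(2)$-valued gauge transformations satisfy
\[
dO_n=O_nA^{(n)}-\tilde A^{(n)}O_n,
\]
and $A^{(n)}(t_n)\to Q$ in $L^4(B(0,1))$. So $(O_n)$ is bounded in $W^{1,4}$, and a subsequence converges to an $SU(2)$-valued map $O$ with $dO=OQ$. Taking the exterior derivative gives $dQ+Q\wedge Q=0$ on $B(0,1)$, which is false. \qed

\section{Quasi-linearity of the Maxwell--Klein--Gordon system}

\subsection{Reduction to the model system}
Let $\beta$ be a divergence-free free wave with $\beta_0=0$, and put $A=\beta+H$. The system
\begin{equation}\label{MKGr}
\Box H_\nu=-\IM(\phi\overline{D_\nu\phi}),\qquad D^\mu D_\mu\phi=0
\end{equation}
has the form \eqref{model} for the unknown $(H,\phi)$, with $V=\R^5\times\mathbb C$ and $J(H,\phi)=(0,i\phi)$. The second equation makes the current divergence free, so $\Box(\p^\mu H_\mu)=0$. If $H$ vanishes near the base of a cone, then $\p^\mu H_\mu=0$ in the cone, and $(A,\phi)$ solves \eqref{MKG} there.

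\subsection{Proof of Theorem \ref{T3}}
Take a real scalar profile $k$ with $\norm{k}^2=\delta^2/25$, and put
\[
h=(0,k),\qquad h_m=\big(0,\ 2\cos(m\theta_1)\,k\big).
\]
A real free wave carries no current. So $W[h]$ solves \eqref{MKGr} with $\beta=0$, it has incoming profile $h$, and (H2) holds. Condition (H1) is clear. Condition (H3) follows from
\[
2\exp(im\theta_1)\cos(m\theta_1)=1+\exp(2im\theta_1)\rightharpoonup1 .
\]
Also $h_m\rightharpoonup0$ and $\norm{h_m}^2\to2\norm{k}^2$.

Theorem \ref{Tmodel} thus gives two sequences of solutions of \eqref{MKG} on $K\cap\{t\geq-T_m\}$, namely $W[h_m]$ and the perturbed solutions. They converge locally to $0$ and to $W[h]$ respectively. Their data at $t=-T_m$ are $(0,0,\phi_0,\phi_1)$ and $(0,E_m,\phi_0,\phi_1)$, with the same real functions $\phi_0,\phi_1$. Multiplying $\phi_0$ and $\phi_1$ by a distant cutoff preserves the Gauss law and changes the norms as little as we wish.

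Lemma \ref{room} also holds for \eqref{MKG}. Approximate the four components of a datum by $(a^0,e^0,\phi_0^0,\phi_1^0)\in C_c^\infty$, and replace $e^0$ by $e^1=e^0-\nabla\varphi$, where
\[
\Delta\varphi=\DIV e^0-\IM\big(\phi_0^0\overline{\phi_1^0}\big).
\]
The right side is small in $\dot H^{-1}$, because $L^{4/3}(\R^4)\subset\dot H^{-1}$. Outside a compact set $e^1$ is harmonic and divergence free, so the last step in the proof of the lemma applies unchanged.

We conclude by choosing $L$, rescaling and inserting the data as in the proof of Theorem \ref{T1}. \qed

\appendix
\section{Energy and decay estimates in a thin shell}

The outer boundary of $K$ is an incoming null cone, and the energy flux through it has a favourable sign. Hence, for $t_0\leq t$,
\begin{equation}\label{energy}
\norm{\p u(t)}_{L^2}\leq\norm{\p u(t_0)}_{L^2}+\int_{t_0}^t\norm{\Box u(s)}_{L^2}\,ds .
\end{equation}

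\begin{lemma}
Let $t\leq-\max(1,L)$. Let $u$ be smooth in $K$ near the slice $\{t\}\times\Sigma_t$, and suppose that it vanishes where $t+|x|\leq0$. Then, with $C$ depending only on $L$,
\begin{align}
\norm{u(t)}_{L^2}&\leq C\norm{\nabla u(t)}_{L^2},\label{poinc}\\
\norm{u(t)}_{L^\infty}&\leq C|t|^{-3/4}\Big(\sum_{|I|\leq2}\norm{Z^I\nabla u(t)}_{L^2}+|t|\norm{\Box\nabla u(t)}_{L^2}\Big).\label{sob}
\end{align}
\end{lemma}

\begin{proof}
On the support of $u(t)$ we have $|t|\leq r\leq|t|+L\leq2|t|$, and
\begin{equation}\label{ftc}
|u(t,r\omega)|\leq\int_{|t|}^{|t|+L}|\nabla u(t,r'\omega)|\,dr' .
\end{equation}
This gives \eqref{poinc}.

For a function $z$ on the shell we have the identities
\[
r^{-2}\Delta_{\Sp}z=\Box z+(\p_t-\p_r)(\p_t+\p_r)z-\frac3r\p_rz,\qquad t(\p_t-\p_r)=S-(t+r)\p_r .
\]
Here $0\leq t+r\leq L$, and both $S$ and $\p_r$ annihilate $x/r$. Therefore
\begin{equation}\label{ang}
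|\Delta_{\Sp}z|\leq C|t|\sum_{|I|\leq2}|Z^Iz|+Ct^2|\Box z| .
\end{equation}
By Agmon's inequality on $\Sp$, and since $|t|\geq1$,
\[
\norm{z}_{L^\infty(\Sp)}\leq C\norm{z}_{L^2(\Sp)}^{1/4}\norm{z}_{H^2(\Sp)}^{3/4}\leq C|t|^{3/4}\Big(\norm{z}_{L^2(\Sp)}+|t|^{-1}\norm{\Delta_{\Sp}z}_{L^2(\Sp)}\Big).
\]
Apply this and \eqref{ang} to $z=\nabla u$ on each sphere of radius $r'$, insert the result in \eqref{ftc}, and use the Cauchy--Schwarz inequality in $r'$. The volume element $r'^3\,dr'\,d\omega$ contributes a factor $|t|^{-3/2}$, and \eqref{sob} follows.
\end{proof}

\end{document}
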